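\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\varepsilon}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Counting solutions of the Lane--Emden equation]{Degree counting and exponentially many nodal solutions for the Lane--Emden equation in dimension two}
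\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count solutions of arbitrary sign of
\[
-\Delta u=|u|^{p-1}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\]
in a smooth bounded planar domain, for large $p$ and under any fixed bound on $p\int_\Omega|\nabla u|^2$. We compute the Leray--Schauder degree for every concentration type. The generating function is $Z^{\chi(\Omega)}$, where $Z$ is an explicit series with one term for each radial solution in the disc. We also compute a rotation equivariant count in the disc and in the annulus. As a consequence, in every domain, for all large $n$ that are not perfect squares and all $p\ge p_0(\Omega,n)$, there are at least $2^n/(4n^3)$ nodal solutions with $n$ peaks, counted with multiplicity. No assumption is made on the symmetry or the topology of $\Omega$, or on its Kirchhoff--Routh functions.
\end{abstract}

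\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a smooth bounded domain with $g\ge0$ holes, so that $\chi(\Omega)=1-g$. We are concerned with the number of solutions of the Lane--Emden problem
\begin{equation}\label{P}\tag{$\mathscr P_p$}
\begin{cases}
-\Delta u=|u|^{p-1}u&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega
\end{cases}
\end{equation}
when $p$ is large. The associated functional on $H_0^1(\Omega)$ and the scaled energy of a solution are
\[
J_p(u)=\frac12\int_\Omega|\nabla u|^2-\frac1{p+1}\int_\Omega|u|^{p+1},\qquad E_p(u)=p\int_\Omega|u|^{p+1}.
\]

Positive solutions with bounded scaled energy are well understood. They develop $n$ peaks of height $\sqrt e$, and $E_p\to8\pi en$ \cite{RW,DGIP,Th}. Such solutions exist for all $n$ if $g\ge1$ \cite{EMP1}, and their Morse index and local degree are studied in \cite{ILY}. The lowest level for nodal solutions is $16\pi e$. Solutions at this level were constructed by Esposito, Musso and Pistoia \cite{EMP2} and analysed by Grossi, Grumiau and Pacella \cite{GGP1}. Chen, Cheng and Zhao \cite{CCZ} obtained sharp estimates for them, and proved that they are non-degenerate when they concentrate at a non-degenerate critical point of the Kirchhoff--Routh function.

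At higher levels, bubbles of opposite signs can form towers and clusters \cite{GGP2,DIP,IS,PR,BIP}. A general bubble tree decomposition was recently obtained by Wang, Wei, Wu and Zhao \cite{WWWZ}. Much less is known about which configurations occur, and how often. Even for separated peaks one needs critical points of a Kirchhoff--Routh function that is unbounded in both directions. These have been found for up to four alternating peaks in general domains, and for more peaks under assumptions of symmetry or topology; see \cite{BPW,BP,Ku}.

Our first result shows that the number of nodal solutions grows exponentially with the energy in every domain. The \emph{multiplicity} of an isolated solution is the total dimension of its rational critical groups for $J_p$. It equals one for a non-degenerate solution. An infinite set of solutions counts as infinite.

\begin{theorem}\label{thm-exp}
There is an absolute constant $n_0$ with the following property. Let $\Omega\subset\R^2$ be any smooth bounded domain, $\e>0$ and $n\ge n_0$. If $g=0$, assume that $n$ is not a perfect square. Then for all sufficiently large $p$, problem \eqref{P} has at least
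\[
\frac{2^n}{4n^3}
\]
nodal solutions, counted with multiplicity, which have Morse index at most $4n$ and satisfy
\[
|E_p(u)-8\pi en|<\e,\qquad \big|\|u\|_\infty-\sqrt e\big|<\e.
\]
For $g\ge1$ this holds for every $n\ge2$, with the lower bound $\frac{2^n-2}{n(2n+1)}$ if $g=1$ and $(2^n-2)\binom{n+g-2}{n}$ if $g\ge2$.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item[(1)] For a given $p$, non-degeneracy of the solutions is a generic property of the domain \cite{ST}. When it holds, the solutions counted above are distinct. For comparison, the symmetric min-max scheme provides one pair of solutions for each value of the genus.
\item[(2)] The threshold for $p$ depends on $\Omega$, $n$ and $\e$. Perfect squares are excluded for $g=0$ because Theorem \ref{thm-orb} below does not cover configurations of $n_+$ positive and $n_-$ negative peaks with $(n_+-n_-)^2=n$.
\end{itemize}
\end{remark}

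Theorem \ref{thm-exp} comes from exact counting formulas that include all towers and clusters. To state them we recall the behavior of radial solutions. Let $\theta_0=2$ and define $\gamma_m>0$ and $\theta_m>2$, $m\ge1$, by
\begin{equation}\label{gam}
\gamma_m=(\theta_{m-1}+2)e^{2/(\theta_{m-1}+2)}=(\theta_m-2)e^{-2/(\theta_m-2)}.
\end{equation}
The sequence $\gamma_m$ is increasing, with $\gamma_1=4\sqrt e$ and $\gamma_2\approx14.5$.

\begin{theoremA}[Ianni and Salda\~na \cite{IS}]
In the unit disc, for all $p>1$ and $m\ge1$, problem \eqref{P} has exactly two radial solutions $\pm u_{m,p}$ with $m$ nodal domains. Moreover $E_p(u_{m,p})\to\frac\pi2\gamma_m^2$ as $p\to\infty$.
\end{theoremA}

We say that a solution $u$ has the \emph{$r$-clusters} $\mathcal C_1,\dots,\mathcal C_n$ if these are nonempty sets of diameter less than $r$, with mutual distances greater than $10r$, whose union is $\{|u|\ge1/2\}$. There is at most one such decomposition. The \emph{charge} of $\mathcal C_j$ is $\frac p{2\pi}\int_{\mathcal C_j}|u|^{p-1}u$. The next statement allows us to sort solutions by their charges.

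\begin{proposition}\label{prop-type}
There is a locally finite set $\mathcal Q\subset\R\setminus\{0\}$, independent of $\Omega$, such that for each $E>0$ and each sufficiently small $\delta>0$ the following holds for large $p$. Every solution of \eqref{P} with $E_p(u)\le E$ has $e^{-\delta p}$-clusters. Their charges are $q_j+o(1)$ with $q_j\in\mathcal Q$, and $E_p(u)=\frac\pi2\sum_jq_j^2+o(1)$, uniformly in $u$.
\end{proposition}

The \emph{type} of $u$ is $\n=(n_q)_{q\in\mathcal Q}$, where $n_q=\#\{j:q_j=q\}$. We write
\[
|\n|=\sum n_q,\qquad E(\n)=\frac\pi2\sum n_qq^2,\qquad X^\n=\prod X_q^{n_q},
\]
where the $X_q$ are formal variables, and $[\,\cdot\,]_\n$ denotes the coefficient of $X^\n$. Fix any $E>E(\n)$. For large $p$ the solutions of type $\n$ form a compact set $\Sigma_p(\n)$ that is isolated from all other solutions. Hence it has a Leray--Schauder degree $\deg\Sigma_p(\n)$ with respect to the map $\nabla J_p$. Put
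\begin{equation}\label{Z}
Z(X)=1+\sum_{m\ge1}(-1)^m\big(X_{\gamma_m}+X_{-\gamma_m}\big).
\end{equation}

\begin{theorem}\label{thm-deg}
For every smooth bounded domain $\Omega\subset\R^2$, every type $\n$ and all sufficiently large $p$,
\[
\deg\Sigma_p(\n)=\big[Z^{\chi(\Omega)}\big]_\n .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $g\ge2$. For any finite list of numbers $\pm\gamma_m$, with arbitrary signs and repetitions, and for large $p$, there is a solution whose clusters have these limit charges. In particular, for large $E$ and $p\ge p_0(\Omega,E)$ there are at least $\exp(cE^{1/3})$ distinct solutions with $E_p(u)\le E$, where $c>0$ is absolute.
\end{corollary}

\begin{remark}
Theorem \ref{thm-deg} is the counterpart for nodal solutions of the Chen--Lin formula for mean field equations \cite{CL}. Keeping only $x=X_{\gamma_1}$ gives the factor $(1-x)^{\chi}$ of that theory. See also the recent formula for the $SU(3)$ Toda system in \cite{LLWYZ}. Those proofs construct the bubbling solutions and add up their local degrees. Here the possible bubbles are not classified, and we construct none of them. The formula shows that a type has degree zero as soon as it contains a charge other than $\pm\gamma_m$.
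\end{remark}

If $g\le1$, all degrees with $|\n|\ge2$ vanish, so Theorem \ref{thm-exp} needs a finer invariant. In a disc or a round annulus, non-radial solutions come in orbits of the rotation group. If the orbits in $\Sigma_p(\n)$ are non-degenerate, with Morse indices $\mu_i$ and isotropy groups $\Z_{k_i}$, we put $\orb\Sigma_p(\n)=\sum_i(-1)^{\mu_i}/k_i$. In general this number is defined by perturbation; see Section \ref{sec-pre}.

\begin{theorem}\label{thm-orb}
Let $\n\ne0$ be a type and let $p$ be sufficiently large.
\begin{itemize}
\item[(1)] In a round annulus, $\orb\Sigma_p(\n)=[\log Z]_\n$.
\item[(2)] In a disc, $\Sigma_p(\n)$ is empty if $(\sum n_qq)^2>\sum n_qq^2$, while
\[
\orb\Sigma_p(\n)=[Z\log Z]_\n\qquad\text{if}\quad\Big(\sum n_qq\Big)^2<\sum n_qq^2 .
\]
\end{itemize}
\end{theorem}

For $n_\pm$ clusters of charge $\pm\gamma_1$, the coefficient in (2) is $(n-2)!/(n_+!\,n_-!)$, where $n=n_++n_-$. The factor $(n-2)!$ also occurs in O'Neil's count of stationary point vortices in the plane \cite{ON}.

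We now describe the proofs. The type of a solution is preserved under large deformations of the equation. We insert a coefficient $e^{Tw}$, with $w$ a Morse function and $T$ large, which drives all clusters to the critical points of $w$. This is in the spirit of Witten's deformation \cite{Wi}. The generating function then becomes a product of local factors. These are identified by applying the same product formula in the disc, where rotation invariance leaves only the radial solutions. For Theorem \ref{thm-orb} we add an artificial torque parameter, as in the degree theory for circle actions \cite{Da,IV}, and localize again. Finally, equivariant Morse theory turns the orbit count into a lower bound for ordinary homology, which survives when the symmetry is destroyed. Equivariant Morse theory was used earlier to count central configurations \cite{Pa}.

Section \ref{sec-pre} contains the finite-dimensional and topological tools. Section \ref{sec-asy} treats the limit $p\to\infty$ and proves Proposition \ref{prop-type}. Theorem \ref{thm-deg} and Corollary \ref{cor} are proved in Section \ref{sec-deg}, Theorem \ref{thm-orb} in Section \ref{sec-orb}, and Theorem \ref{thm-exp} in Section \ref{sec-exp}.

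\medskip
\noindent\textbf{Notations.} The letters $C,c$ stand for positive constants that do not depend on $p$. We write $B(x,r)$ for an open disc, $\nu$ for the outer normal, and $G_D$ for the Dirichlet Green function of an open set $D$, extended by zero. The norm of $H_0^1$ is $\|u\|=\|\nabla u\|_2$. Cohomology has rational coefficients.

\section{Preliminaries}\label{sec-pre}

\subsection{Balanced trees}

In Section \ref{sec-exp} we shall modify the nonlinearity, so we allow for this from the start. Call $h\in C^\infty(\R)$ \emph{admissible} if it is odd, concave on $[0,\infty)$, equal to the identity on $[-1,1]$, and $\frac12\le h'\le1$. Put
\[
f_p=|h|^{p-1}h,\qquad F_p(s)=\int_0^sf_p,\qquad b(t)=h^{-1}(e^{2t}).
\]
The function $b$ is strictly convex, and $e^{2t}\le b\le2e^{2t}\le b'\le4e^{2t}$. Also
\begin{equation}\label{F}
\frac{|h|^{p+1}}{p+1}\le F_p\le\frac{2sf_p}{p+1},\qquad \frac{pF_p}{|f_p|}\to\frac{|h|}{h'}\quad\text{locally uniformly in }\R\setminus\{0\}.
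\end{equation}
Problem \eqref{P} corresponds to $h=\mathrm{id}$ and $b(t)=e^{2t}$.

\begin{definition}
A \emph{balanced tree} is a finite rooted tree whose root has exactly one child, together with numbers $(t_v,s_v)$ for each vertex, equal to $(0,0)$ at the root, and a number $\Gamma_v$ for each non-root vertex. Write $v^-$ for the parent of $v$, and put $m_v=\Gamma_v-\sum_{v'}\Gamma_{v'}$, where $v'$ runs over the children of $v$. At each non-root vertex we require:
\begin{itemize}
\item[(T1)] $t_v>t_{v^-}$ and $s_v-s_{v^-}=\Gamma_v(t_v-t_{v^-})$;
\item[(T2)] $\Gamma_v^2-\sum_{v'}\Gamma_{v'}^2=2|m_v|\,b'(t_v)$;
\item[(T3)] if $m_v\ne0$ then $s_v=\sgn(m_v)b(t_v)$, and if $m_v=0$ then $v$ has at least two children.
\end{itemize}
The \emph{charge} $\Gamma$ of the tree is the value of $\Gamma_v$ at the child of the root. Its \emph{energy} is $2\pi\sum_vm_vs_v$.
\end{definition}

For $h=\mathrm{id}$ these conditions correspond to the identities in \cite[Theorem 1.8]{WWWZ}. Summing (T2) over $v$ and its descendants gives
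\begin{equation}\label{sumT2}
\Gamma_v^2=2\sum_{v''\succeq v}|m_{v''}|\,b'(t_{v''}).
\end{equation}
At a leaf $|\Gamma_v|=2b'(t_v)\ge4$, so $4\le|\Gamma_v|\le|\Gamma|$ for all $v$. If $h=\mathrm{id}$, the energy equals $\frac\pi2\Gamma^2$. In that case the trees with one edge have $t_v=\frac14$, $s_v=\pm\sqrt e$ and $\Gamma=\pm\gamma_1$. We call these two trees \emph{simple}.

\begin{lemma}\label{lem-bdd}
For balanced trees of energy at most $E$, the number of vertices and all the numbers $t_v,s_v,\Gamma_v$ are bounded in terms of $E$ alone.
\end{lemma}

\begin{proof}
By \eqref{sumT2}, $|\Gamma|\le\Lambda:=(4E/\pi)^{1/2}$ and there are at most $\Lambda^2/16$ leaves. At a leaf $e^{2t_v}\le|s_v|\le\Lambda t_v$, which bounds all $t_v$ and $s_v$. It remains to bound the length of a chain of vertices with one child. Let $v$ have the single child $v'$, and say $m_v>0$. Then (T2) gives $\Gamma_v+\Gamma_{v'}=2b'(t_v)$, so $\Gamma_{v'}<b'(t_v)$. By convexity $s_{v'}<b(t_{v'})$. Hence, if $m_{v'}\ne0$, then $s_{v'}=-b(t_{v'})$ and $t_{v'}-t_v\ge2/\Lambda$.
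\end{proof}

The \emph{shape} of a balanced tree consists of the rooted tree and the signs $\sigma_v=\sgn m_v\in\{0,\pm1\}$. For a given shape, let $z$ collect the variables $\Gamma_v$, $t_v$, and those $s_v$ for which $\sigma_v=0$. Set $s_v=\sigma_vb(t_v)$ at the other non-root vertices, and define
\begin{equation}\label{L}
\begin{split}
L(z)&=\sum_v\Big(2\Gamma_v(s_v-s_{v^-})-\Gamma_v^2(t_v-t_{v^-})\Big)\\
&=\sum_v\Big(2m_vs_v-\Big(\Gamma_v^2-\sum_{v'}\Gamma_{v'}^2\Big)t_v\Big).
\end{split}
\end{equation}
Differentiate the first expression in $\Gamma_v$ and the second in $t_v$ and $s_v$. This shows that a balanced tree is a critical point of $L$, and that $L=\sum m_vs_v$ at every critical point. If $h=\mathrm{id}$, this critical value equals $\Gamma^2/4$ and $L$ is real analytic. The \L ojasiewicz inequality \cite{Lo} states that near any point $z_0$ an analytic function satisfies
\begin{equation}\label{loj}
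|L(z)-L(z_0)|^\kappa\le C|\nabla L(z)|\qquad\text{for some }\kappa\in(0,1).
\end{equation}
In particular it has finitely many critical values on each compact set.

Let $\mathcal Q$ be the set of charges of balanced trees for $h=\mathrm{id}$.

\begin{lemma}\label{lem-gap}
Let $h=\mathrm{id}$. The set $\mathcal Q$ is locally finite. For each $E$ there is $\delta_0>0$ such that every balanced tree of energy at most $E$ has the following properties:
\begin{itemize}
\item[(1)] $t_v\ge\delta_0$ at all non-root vertices;
\item[(2)] if the tree is not simple, some leaf has $t_v\ge\frac14+\delta_0$. In particular $|\Gamma|>\gamma_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Local finiteness follows from Lemma \ref{lem-bdd} and \eqref{loj}.

(1) Let $v$ be the child of the root and $t=t_v$. If $m_v\ne0$, then $t\ge1/|\Gamma|$. Otherwise $v$ has $k\ge2$ children, whose slopes $\Gamma_1,\dots,\Gamma_k$ add up to $\Gamma$. The line through $(t,\Gamma t)$ with slope $\Gamma_i$ vanishes at $\tau_i=t(1-\Gamma/\Gamma_i)$. Take the $i$-th child with its descendants, give it a root at $(\tau_i,0)$, and apply the map
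\[
(t_{v'},s_{v'},\Gamma_{v'})\mapsto(t_{v'}-\tau_i,\ e^{-2\tau_i}s_{v'},\ e^{-2\tau_i}\Gamma_{v'}).
\]
The result is a critical point of the function $L$ of this smaller shape, in a compact set that depends only on $E$. (Its first edge need not have positive length.) Therefore $\Gamma_ie^{-2\tau_i}$ lies in a finite set that depends only on $E$. The same is then true of
\[
\sum_i\Gamma_ie^{-2\tau_i}-\Gamma=2(k-1)\Gamma t+O(t^2).
\]
Since $|\Gamma|\ge4$, the positive number $t$ cannot be arbitrarily small.

(2) Choose a non-root vertex $v$ that has children, all of which are leaves $v_i$. At a leaf $\Gamma_i=4s_{v_i}$, so $s_v=\Gamma_i(t_v+\frac14-t_{v_i})$. Suppose that $t_{v_i}<t_v+\frac14$ for all $i$. Then $s_v$ and all $\Gamma_i$ have the same sign, say positive. Moreover $4s_v<\Gamma_i$ and $m_v\ge0$. But (T2) reads
\[
m_v^2+2m_v\sum_i\Gamma_i+\sum_{i\ne j}\Gamma_i\Gamma_j=4m_vs_v .
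\]
This forces $m_v=0$ and a single child, contrary to (T3). So some $t_{v_i}\ge t_v+\frac14$.
\end{proof}

Other families of trees might have the same total energy as $n$ simple trees. The next lemma removes such coincidences.

\begin{lemma}\label{lem-h}
For each $n\ge1$ there are $M>\sqrt e$, $\e_0>0$ and an admissible $h$, equal to the identity on $[-M,M]$, with the following property. Every finite family of balanced trees for $h$ whose total energy lies in $[8\pi en-\e_0,8\pi en+\e_0]$ consists of $n$ simple trees.
\end{lemma}

\begin{proof}
Take $\delta_0$ for $E=8\pi en+1$ and put $M=e^{1/2+\delta_0}$. Let $\phi$ be smooth and odd, zero on $[0,M]$, positive and convex on $(M,\infty)$, with $\phi'\le1$. For $0<\eta<1$ define an admissible $h_\eta$ by $h_\eta^{-1}(s)=s+\eta\phi(s)$. We claim that $h=h_\eta$ and $\e_0=\eta^2$ work for small $\eta$.

If not, there are exceptional families along a sequence $\eta\to0$. By Lemma \ref{lem-bdd} we may assume that their shapes are fixed and that their variables $z_\eta$ converge to some $z_0$. Each family has a vertex with $e^{2t_v}>M$. Otherwise its trees would be balanced for $h=\mathrm{id}$, hence simple by Lemma \ref{lem-gap}, and there would be $n$ of them.

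In the limit family contract the edges of length zero, erase the vertices with $m_v=0$ and one child, and separate the edges at the roots. The masses $m_v$ that merge at a vertex have the same sign, so (T2) is preserved. We obtain balanced trees for $h=\mathrm{id}$, of total energy $8\pi en$, with a vertex where $e^{2t_v}\ge M$. One of them is thus not simple. By Lemma \ref{lem-gap} it has a leaf with $e^{2t_v}>M$. Consequently
\[
D:=\lim_{\eta\to0}\sum_v|m_v|\phi(e^{2t_v})>0 .
\]
Let $L_\eta$ be the sum of the functions \eqref{L} over the family. Then
\[
L_\eta=L_0+2\eta\sum_v\sigma_vm_v\phi(e^{2t_v}).
\]
Hence $\nabla L_0(z_\eta)=O(\eta)$, and \eqref{loj} gives $L_0(z_\eta)=L_0(z_0)+o(\eta)=4en+o(\eta)$. The total energy is therefore $2\pi L_\eta(z_\eta)=8\pi en+4\pi D\eta+o(\eta)$. This contradicts the choice $\e_0=\eta^2$.
\end{proof}

\subsection{Degrees and orbit counts}

For a compact perturbation of the identity, an \emph{isolated set} of zeros is a compact, relatively open subset $\Sigma$ of the zero set. Its degree $\deg\Sigma$ is the Leray--Schauder degree on a small neighborhood. If $\Sigma$ is an isolated set of zeros of a homotopy, all its slices have the same degree. We also use the following fact \cite{IV}.

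\begin{itemize}
\item[(S)] If the map is equivariant under a linear isometric action of $S^1$ and $\Sigma$ is invariant, then $\deg\Sigma$ equals the corresponding degree for the restriction of the map to the subspace of fixed points.
\end{itemize}

Let $R_\alpha$, $\alpha\in\R/2\pi\Z$, be such an action on a Hilbert space $H$. Let $J$ be an invariant $C^2$ functional whose gradient is a compact perturbation of the identity, and let $\Sigma$ be an invariant isolated set of critical points. A \emph{phase} of weight $N\ge1$ is a continuous map $\Theta:\Sigma\to\R/2\pi\Z$ with
\[
\Theta(R_\alpha u)=\Theta(u)+N\alpha.
\]
It extends to an invariant neighborhood: extend $e^{i\Theta}$ continuously, average over the group with the factor $e^{-iN\alpha}$, and normalize. If a phase exists, each isotropy group in $\Sigma$ is a $\Z_k$ with $k\mid N$.

Let $P$ be the orthogonal projection onto a sufficiently large finite-dimensional invariant subspace. Near $\Sigma$ the Hessian of $J$ is positive definite on $\ker P$, so the Lyapunov--Schmidt reduction gives an invariant function on an open subset of $PH$. Invariant Morse functions are dense \cite{Wa}; see also \cite[Chapter I]{Ch}. Hence a $C^2$-small invariant perturbation of $J$ near $\Sigma$ replaces $\Sigma$ by finitely many non-degenerate critical orbits. If $\Sigma$ has a phase, let $\mu_i$ and $\Z_{k_i}$ be their Morse indices and isotropy groups, and set
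\[
\orb\Sigma=\sum_i\frac{(-1)^{\mu_i}}{k_i}.
\]
We write $\orb_k\Sigma$ for the same number computed for the restriction of $J$ to the subspace fixed by $\Z_k$, with the same action of $S^1$.

\begin{lemma}\label{lem-orb}
Let $Au=\frac d{d\alpha}R_\alpha Pu|_{\alpha=0}$ and $\theta_*\in\R/2\pi\Z$. Then $N\orb\Sigma$ is the degree of the map
\begin{equation}\label{aug}
(u,\lambda)\mapsto\big(\nabla J(u)-\lambda Au,\ \Theta(u)-\theta_*\big)\in H\times\R
\end{equation}
near $\{u\in\Sigma:\Theta(u)=\theta_*\}\times\{0\}$. Consequently $\orb$ is well defined, additive, and constant along invariant homotopies of isolated sets with a phase. If $J=J_1\oplus J_2$, $\Sigma=\Sigma_1\times\Sigma_2$ and $\Sigma_1$ has a phase, then
\begin{equation}\label{prod}
\orb\Sigma=\orb\Sigma_1\cdot\deg\Sigma_2 .
\end{equation}
\end{lemma}

\begin{proof}
The gradient of the reduced function is orthogonal to $Au$, and $Au\ne0$ near $\Sigma$. So every zero of \eqref{aug} has $\lambda=0$, both before and after the perturbation. The $i$-th orbit contains $N/k_i$ zeros. Near each of them we may replace $\Theta$ by a smooth function with the same values on the orbit. In the variables $(\alpha,\lambda)$, where $\alpha$ parametrizes the orbit, the linearization is $(\alpha,\lambda)\mapsto(-\lambda,N\alpha)$, which has positive determinant. The normal directions contribute $(-1)^{\mu_i}$. This proves the first assertion.

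For \eqref{prod}, use the phase of $\Sigma_1$ and deform $A=(A_1,A_2)$ to $(A_1,0)$. The first equation still forces $\lambda=0$, and the product formula for the degree applies.
\end{proof}

\section{Asymptotic behavior of solutions with bounded energy}\label{sec-asy}

We need compactness for a class of problems that contains all our deformations. Fix an admissible $h$ and open sets $\omega'\Subset\omega\Subset\Omega$, where $\omega$ is smooth and possibly disconnected. Let $K$ range over a compact family of positive functions in $C^2(\overline\Omega)$. Consider
\begin{equation}\label{Q}
u(x)=\int_\Omega G_\tau(x,y)K(y)f_p(u(y))\,dy,\qquad G_\tau=(1-\tau)G_\Omega+\tau G_\omega,
\end{equation}
in one of two cases:
\begin{itemize}
\item[(I)] $\tau=0$;
\item[(II)] $\tau\in[0,1]$, and $|u|\le\frac12$ in $\Omega\setminus\omega'$.
\end{itemize}
Thus $-\Delta u=Kf_p(u)$ in $\Omega$ in case (I), and in $\omega$ in case (II). We put $E_p(u)=p\int_\Omega Kuf_p(u)$, and the charge of a set $\mathcal C$ is $\frac p{2\pi}\int_{\mathcal C}Kf_p(u)$. If the differential equation holds in $D$ and $Y$ is a holomorphic vector field, we have the Pohozaev identity
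\begin{equation}\label{poh}
\int_DF_p(u)\dv(KY)=\int_{\partial D}(Y\cdot\nabla u)\partial_\nu u+\Big(KF_p(u)-\frac12|\nabla u|^2\Big)Y\cdot\nu .
\end{equation}

For \eqref{P} itself, the estimates in Step 1 below go back to \cite{DIP}, and a finer description of the bubbles is given in \cite{WWWZ}. We give a direct proof that covers \eqref{Q}.

\begin{proposition}\label{prop-tree}
Let $u_p$ solve \eqref{Q} along a sequence $p\to\infty$, with $E_p(u_p)\le E$, $K_p\to K$ and $\tau_p\to\tau$. After passing to a subsequence, there are finitely many balanced trees, with charges $q_j$, and points $y_{j,p}$ with $|u_p(y_{j,p})|\ge\frac34$, such that the following hold.
\begin{itemize}
\item[(1)] $E_p(u_p)$ tends to the total energy of the trees, and $\|u_p\|_\infty\to\max_v|s_v|$. If there are no trees, then $u_p=0$ for large $p$.
\item[(2)] The set $S$ of the limits of the $y_{j,p}$ lies in $\Omega$, and in $\overline{\omega'}$ in case \textup{(II)}. Let $\Gamma_a$ and $E_a$ be the sums of $q_j$ and of $\frac\pi2q_j^2$ over those $j$ with $y_{j,p}\to a$. Then
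\[
p^2K_pF_p(u_p)\,dx\rightharpoonup\sum_{a\in S}E_a\delta_a,\qquad pu_p\to u_*:=2\pi\sum_{a\in S}\Gamma_aG_\tau(\cdot,a).
\]
The second limit holds in $C^1_{loc}(\overline\Omega\setminus S)$ in case \textup{(I)} and in $C^1_{loc}(\omega\setminus S)$ in case \textup{(II)}.
\item[(3)] $|y_{j,p}-y_{l,p}|\ge e^{-o(p)}$ for $j\ne l$. Let $\delta>0$ satisfy $8\delta|q_j|\le1$ for all $j$ and $2\delta<t_v$ for all non-root vertices. Then $\{|u_p|\ge\frac12\}$ is covered by the discs $B(y_{j,p},e^{-2\delta p})$, and their charges tend to $q_j$. If the $j$-th tree is simple, $u_p$ has constant sign in $B(y_{j,p},2e^{-\delta p})$.
\end{itemize}
\end{proposition}

\begin{proof}
We drop the index $p$ from $u$ and $K$, and extend $u$ by zero. Put $\rho=pK|f_p(u)|$, so that $\int\rho\le2E+o(1)$.

\smallskip
\emph{Step 1. Pointwise estimates.}
The standard bounds for Green functions give
\begin{equation}\label{green}
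p|u(x)|\le C\int\big(1+\big|\log|x-y|\big|\big)\rho(y)\,dy,\qquad p|\nabla u(x)|\le C\int\frac{\rho(y)}{|x-y|}\,dy .
\end{equation}
The first bound yields $\|u\|_\infty\le\frac Cp(1+\log^+\|\rho\|_\infty)\le C(1+\log^+\|u\|_\infty)$. Hence $|u|\le C$ and $\rho+|\nabla u|\le e^{Cp}$. If $\rho<1$ everywhere, then $\|u\|_\infty\le C/p$ and $\|u\|_\infty\le C\|u\|_\infty^p$, so $u=0$. We exclude this case from now on.

Write $r(x)=\rho(x)^{-1/2}$. Call $x$ \emph{good} if $\rho(x)\ge1$ and $\rho\le4\rho(x)$ on $B(x,r(x))$. At a good point $|u(x)|\ge\frac34$, and \eqref{green} gives $p|\nabla u|\le C/r(x)$ on $B(x,r(x)/2)$. Therefore
\begin{equation}\label{good}
|u|\ge\tfrac12\quad\text{and}\quad c\,r(x)^{-2}\le\rho\le4r(x)^{-2}\qquad\text{on }B(x,r(x)/2).
\end{equation}
If $\rho(x)\ge1$ and $x$ is not good, we can move by less than $r(x)$ to a point where $r$ is less than half as large. By iteration we reach a good point $y$ with $|x-y|\le2r(x)$ and $r(y)\le r(x)$.

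Now choose good points $x_1,x_2,\dots$ with disjoint discs $B(x_i,r(x_i))$, taking each radius at most twice the infimum of the radii still available. By \eqref{good} the process stops after a bounded number of steps, which we may assume constant. Put $d(x)=\min_i|x-x_i|$. Then $d(y)\le3r(y)$ at every good point, and so $d(x)\le5r(x)$ whenever $\rho(x)\ge1$. Splitting the integrals in \eqref{green} at $|x-y|=d(x)/2$, we obtain
\begin{equation}\label{point}
d^2\rho\le C,\qquad p\,d\,|\nabla u|\le C,\qquad p|u|\le C(1+|\log d|)\qquad\text{in }\Omega.
\end{equation}
In particular there is $t_0>0$ such that $|u|<\frac12$ where $d\ge e^{-t_0p}$. By \eqref{good}, $e^{-Cp}\le r(x_i)\le Ce^{-t_0p}$.

\smallskip
\emph{Step 2. There is no concentration at the boundary.}
Let $S$ be the set of limits of the $x_i$. The measures $pKf_p(u)\,dx$ converge to a measure $2\pi\sum_{a\in S}\Gamma_a\delta_a$. This gives the stated convergence of $pu$, where points of $S\cap\partial\Omega$ do not contribute to $u_*$. In case (II) it is clear that $S\subset\overline{\omega'}$.

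In case (I) suppose that $a\in S\cap\partial\Omega$. Map a one-sided neighborhood of $a$ conformally onto a half-disc, with $a$ going to the center, and let $Y$ be the pull-back of the radial field. Near $a$, the field $Y$ is tangent to $\partial\Omega$, $|Y|\le C|x-a|$ and $\dv(KY)\ge c$. Apply \eqref{poh} in $\Omega\cap B(a,r)$. Since $u_*$ is smooth near $a$, we get
\[
\limsup_{p\to\infty}\ p^2\int_{B(a,r)}F_p(u)\le Cr^2 .
\]
For small $r$ this contradicts \eqref{good} and \eqref{F}.

\smallskip
\emph{Step 3. The limit in logarithmic scale.}
We may assume that $t_{il}=-\lim\frac1p\log|x_i-x_l|\in[0,\infty)$ exists for $i\ne l$. Let $U_{i,p}(t)$ be the mean of $u$ over $\partial B(x_i,e^{-pt})$, $t>0$. Its derivative is the charge of $B(x_i,e^{-pt})$, which is bounded. Hence $U_{i,p}$ converges locally uniformly to a Lipschitz function $U_i$, and $U_i$ is constant for large $t$.

If $t$ is none of the numbers $t_{il}$, then $d\ge\frac12e^{-pt}$ on this circle, and by \eqref{point} the oscillation of $u$ on it is $O(1/p)$. Using \eqref{point} again, we find
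\[
|U_i(t)|\le Ct,\qquad |U_i(t)|\le b(t),\qquad U_i=U_l\ \text{ on }(0,t_{il}].
\]
Set $U_i=0$ for $t\le0$. For $x\in\Omega$, let $x_{i(x)}$ be a nearest selected point and $t(x)=-\frac1p\log d(x)$. On the segment from $x$ to $x_{i(x)}$ the nearest point does not change. So by \eqref{point}, $u$ is uniformly Lipschitz on this segment as a function of $t$. Together with $|\nabla u|\le e^{Cp}$, this gives
\begin{equation}\label{unif}
u(x)=U_{i(x)}(t(x))+o(1)\qquad\text{uniformly in }\Omega.
\end{equation}

Glue the half-lines $\{i\}\times(0,\infty)$ by identifying $(i,t)$ with $(l,t)$ when $t\le t_{il}$. We obtain a finite union of trees, on which the $U_i$ define a function $U$. Push the measure $\frac p{2\pi}Kf_p(u)\,dx$ forward by $x\mapsto(i(x),t(x))$, and let $m$ be its limit. No mass is lost at $t\le t_0/2$ or at $t=\infty$. If $|U_i(t)|<b(t)$, then \eqref{unif} gives
\begin{equation}\label{small}
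\rho(x)\le e^{-cp}d(x)^{-2}\qquad\text{when $i(x)=i$ and $t(x)$ is close to $t$}.
\end{equation}
Thus $m$ is carried by the contact set $\{|U|=b\}$. By \eqref{unif}, it has the sign of $U$ there, and $|m|$ is the limit of the images of $\rho\,dx/2\pi$. For almost every $t$, the slope $U_i'(t)$ is the $m$-measure of the part of the tree beyond $(i,t)$.

Consider an interval of the $i$-th half-line that contains no $t_{il}$. On it $-U_i''=m$. On a subinterval where $U_i\ne0$, the function $b-|U_i|$ is therefore nonnegative and strictly convex, so it vanishes at most once. Since $b\ge1$ and $U_i$ is Lipschitz and bounded, the contact set is finite. Hence $m$ is a finite sum of atoms $m_v$, and $U$ is piecewise affine.

\smallskip
\emph{Step 4. The balancing condition.}
Let $(i,t)$ be neither a contact point nor a gluing point, and put $r=e^{-pt}$. Differentiate \eqref{Q} and split the integral at $|y-x_i|=re^{\pm\e p}$, with $\e$ small. The annular part is negligible by \eqref{small}, and the outer part contributes $O(e^{-\e p}/r)$ to $p\nabla u$. Hence
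\[
p\nabla u(x)=-U_i'(t)\frac{x-x_i}{r^2}+o\Big(\frac1r\Big)\qquad\text{on }\partial B(x_i,r).
\]
Use \eqref{poh} in $B(x_i,r)$ with $Y=x-x_i$ and multiply by $p^2$. By \eqref{F}, and since $h/h'=b'(t)/2$ at $s=b(t)$, we obtain
\begin{equation}\label{bal}
\pi U_i'(t)^2=2\lim p^2\int_{B(x_i,r)}KF_p(u)=2\pi\sum_{v\text{ beyond }(i,t)}|m_v|\,b'(t_v).
\end{equation}
By \eqref{good}, each component contains an atom. Delete all points that have no atom at or beyond them; $U$ is constant on each deleted piece. Take as vertices the atoms and the remaining branch points, add a root at $t=0$ to each component, and let $s_v$ and $\Gamma_v$ be the values and the slopes of $U$. Then (T1) and (T3) hold, and (T2) follows from \eqref{bal}.

Let $y_{j,p}$ be one of the points $x_i$ of the $j$-th component. Assertions (1) and (2) follow from \eqref{unif} and \eqref{bal}. Points in different components have $t_{il}=0$. Since $|U_i|\ge\frac34$ for large $t$, a half-line cannot enter a deleted piece before $t=6\delta$. So points in the same component have $t_{il}>2\delta$. Finally, $|U|\ge\frac12$ requires $t\ge4\delta$, and on the component of a simple tree $U$ does not vanish. Now (3) follows from \eqref{unif}.
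\end{proof}

In the rest of this section and in Sections \ref{sec-deg} and \ref{sec-orb} we take $h=\mathrm{id}$. The next result contains Proposition \ref{prop-type}.

\begin{proposition}\label{prop-iso}
The conclusion of Proposition \ref{prop-type} holds for the solutions of \eqref{Q} with $E_p(u)\le E$, uniformly in $K$ and $\tau$. For each fixed large $p$, the triples $(u,K,\tau)$ form a compact set on which the type is locally constant.
\end{proposition}

\begin{proof}
Take $\delta<\delta_0/2$ with $8\delta(2E/\pi)^{1/2}\le1$, and put $r_p=e^{-\delta p}$. Every sequence has a subsequence to which Proposition \ref{prop-tree} applies. This proves the first assertion, and shows that each cluster contains a point where $|u|\ge\frac34$.

For fixed $p$, compactness in $H_0^1(\Omega)\cap C(\overline\Omega)$ follows from $|u|\le C$. Let $(\tilde u,\tilde K,\tilde\tau)$ be close to $(u,K,\tau)$. Then $\{|\tilde u|\ge\frac12\}$ meets each cluster of $u$ and lies in the $r_p$-neighborhood of their union. So the neighborhood of each cluster of $u$ contains exactly one cluster of $\tilde u$. The charge of this neighborhood is continuous, and it differs from the charge of the cluster by $O(p2^{-p})$. Hence the two types agree.
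\end{proof}

If $E(\n)<E$, the solutions of type $\n$ have $E_p(u)<E$ for large $p$. In case (I) they therefore form an isolated set, also along any path of coefficients $K$. The same is true in case (II) once we know that $|u|<\frac12$ on $\overline\Omega\setminus\omega'$. This will come from the following lemma.

\begin{lemma}\label{lem-loc}
Let $\mathcal W\subset C^2(\overline\Omega)$ be compact. In case \textup{(I)}, assume that $\partial_\nu w<0$ on $\partial\Omega$ for all $w\in\mathcal W$. There are $T_0$ and $C_0$, depending only on $E$, $\mathcal W$ and the domains, with the following property. If $T\ge T_0$ and, in Proposition \ref{prop-tree}, $K_p=e^{Tw_p}$ with $w_p\to w$ in $\mathcal W$, then
\[
|\nabla w(a)|^2\le C_0/T\qquad\text{for all }a\in S.
\]
\end{lemma}

\begin{proof}
All constants in this proof are independent of $T$. We have $E_a\ge8\pi$, while $\#S$ and $\sum|\Gamma_a|$ are bounded in terms of $E$.

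We first show in case (I) that $\dist(S,\partial\Omega)\ge c$. Fix $x_0\in\Omega$ and put $\psi=G_\Omega(\cdot,x_0)$. In a collar $\{\psi\le s_0\}$ the field $Y=\nabla\psi/|\nabla\psi|^2$ is holomorphic, and $Y\cdot\nabla w\ge c$. Choose $s\in[s_0/2,s_0]$ such that $\{\psi=s\}$ has distance at least $c$ from $S$. Apply \eqref{poh} in $\{\psi<s\}$. The integral over $\partial\Omega$ is nonpositive, because $Y\cdot\nu<0$. In the limit we get
\[
\sum_{\psi(a)<s}E_a(cT-C)\le C.
\]
For large $T$ the sum must be empty.

In both cases the regular part of $G_\tau$ now has bounded derivatives on $S\times S$. Apply \eqref{poh} with constant $Y$ in $B(a,r)$, let $p\to\infty$ and then $r\to0$. We obtain
\[
TE_a\nabla w(a)=2\pi\sum_{a'\ne a}\Gamma_a\Gamma_{a'}\frac{a-a'}{|a-a'|^2}+O(1).
\]
Multiply by $\nabla w(a)$ and sum over $a$. Since $\nabla w$ is Lipschitz,
\[
T\sum_aE_a|\nabla w(a)|^2=\pi\sum_{a\ne a'}\Gamma_a\Gamma_{a'}\frac{(a-a')\cdot(\nabla w(a)-\nabla w(a'))}{|a-a'|^2}+O(1)=O(1).\qedhere
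\]
\end{proof}

\section{The degree counting formula}\label{sec-deg}

In this section and the next we fix $E$ and consider only types with $E(\n)<E$. Generating functions are taken modulo the monomials with $E(\n)\ge E$. They have constant term $1$, which comes from $u=0$, and so they are invertible. We use only finitely many compact families $\mathcal W$. These are fixed first, then $T$ is taken large, and then $p$.

Let $w\in C^2(\overline\Omega)$ have no critical point in $\overline\omega\setminus\omega'$. For a component $\omega_i$ of $\omega$, consider the solutions of
\begin{equation}\label{local}
-\Delta u=e^{Tw}|u|^{p-1}u\ \text{ in }\omega_i,\qquad u=0\ \text{ on }\partial\omega_i,\qquad|u|\le\tfrac12\ \text{ in }\omega_i\setminus\omega'.
\end{equation}
Let $Z[\omega_i,w]$ be the series whose coefficient of $X^\n$ is the degree of those of type $\n$.

\begin{lemma}\label{lem-split}
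The solutions of \eqref{Q} in case \textup{(II)}, with $K=e^{Tw}$, $\tau\in[0,1]$ and a given type, form an isolated set. The generating function of their degrees at $\tau=0$ is $\prod_iZ[\omega_i,w]$. Each factor is constant along any given path of functions $w$ without critical points in $\overline\omega\setminus\omega'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-loc} all concentration points lie in $\omega'$, so $|u|<\frac12$ on $\overline\Omega\setminus\omega'$ for large $p$. With Proposition \ref{prop-iso} this gives isolation, also along a path of functions $w$. So the degrees at $\tau=0$ and $\tau=1$ agree. At $\tau=1$ the integral operator takes values in $H_0^1(\omega)=\bigoplus_iH_0^1(\omega_i)$, and on this space it is a direct sum. The type of a solution is the sum of the types of its restrictions. The reduction and product properties of the degree finish the proof.
\end{proof}

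Let $a$ be a non-degenerate critical point of $w$ of Morse index $j$, and use the discs $B(a,r/2)\Subset B(a,r)$. For small $r$, we can deform $w$ to its quadratic Taylor polynomial and then to a standard form $\pm x_1^2\pm x_2^2$ centered at $a$, without creating critical points. We take the same $r$ for the finitely many critical points that will occur. The local factor then depends only on $j$, and we call it $Z_j$. Thus $Z_2$ belongs to a maximum, $Z_1$ to a saddle and $Z_0$ to a minimum.

\begin{lemma}\label{lem-disc}
In the unit disc, $\sum_\n\deg\Sigma_p(\n)X^\n=Z$.
\end{lemma}

\begin{proof}
By (S) we may compute in the space of radial functions. By scaling, $E_p(u_{m,p})$ increases with $m$. For fixed $m$ and large $p$, each cluster of $u_{m,p}$ is rotation invariant, so there is only one. By Theorem A, the limit charges of the two solutions $\pm u_{m,p}$ are $\gamma_m$ and $-\gamma_m$. In particular $\gamma_m\in\mathcal Q$, so $\gamma_m\to\infty$ and only finitely many $m$ matter.

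Let $u=u_{m,p}$ with $u(0)>0$. The function $\zeta=ru'+\frac2{p-1}u$ is a regular radial solution of the linearized equation. We have $\zeta(0)>0$, and $\zeta(1)=u'(1)$ has the sign $(-1)^m$. So $u$ is non-degenerate among radial functions. Its radial Morse index is the number of zeros of $\zeta$ in $(0,1)$, which has the parity of $m$. Hence both $\pm u$ have degree $(-1)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-deg}]
Let $w$ be a Morse function on $\overline\Omega$ with $\partial_\nu w<0$, and let $c_j$ be its number of critical points of index $j$. By Proposition \ref{prop-iso}, the degrees do not change along $K=e^{sTw}$, $0\le s\le1$. By Lemma \ref{lem-loc}, at $s=1$ all solutions satisfy the condition in (II), where $\omega'$ is the union of the small discs around the critical points. Lemma \ref{lem-split} gives
\begin{equation}\label{morse}
\sum_\n\deg\Sigma_p(\n)X^\n=Z_2^{c_2}Z_1^{c_1}Z_0^{c_0}.
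\end{equation}
On the disc there are such functions with $(c_2,c_1,c_0)=(1,0,0)$, $(2,1,0)$ and $(1,1,1)$. By Lemma \ref{lem-disc}, $Z=Z_2=Z_2^2Z_1=Z_2Z_1Z_0$. Therefore
\begin{equation}\label{factors}
Z_2=Z_0=Z,\qquad Z_1=Z^{-1}.
\end{equation}
In general $c_2-c_1+c_0=\chi(\Omega)$, and the theorem follows from \eqref{morse}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\n$ involves only the charges $\pm\gamma_m$ and $|\n|=n$, then
\begin{equation}\label{coef}
\big|[Z^{1-g}]_\n\big|=\binom{n+g-2}{n}\frac{n!}{\prod n_q!}\ne0 .
\end{equation}
From \eqref{gam} we get $\gamma_m\ge\theta_m-4$ and $\gamma_{m+1}\le\theta_m+5$, so $\gamma_m\le9m$. The subsets of $\{\pm\gamma_1,\dots,\pm\gamma_k\}$ thus give $4^k$ different types with $E(\n)\le81\pi k^3$.
\end{proof}

\section{Counting of orbits in the annulus and in the disc}\label{sec-orb}

We use polar coordinates and the action $(R_\alpha u)(r,\theta)=u(r,\theta-\alpha)$. The projection $P$ is onto a sum of Dirichlet eigenspaces. For a solution with clusters $\mathcal C_1,\dots,\mathcal C_n$, let $\xi_j\in\mathbb C$ be the barycenter of the measure $(|u|-\frac12)\,dx$ on $\mathcal C_j$. These points are distinct. By the proof of Proposition \ref{prop-iso}, they depend continuously on $u$ up to order. Hence
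\begin{equation}\label{phases}
2\sum_j\arg\xi_j\qquad\text{and}\qquad\arg\prod_{j\ne l}(\xi_j-\xi_l)
\end{equation}
are phases, of weight $2n$ in an annulus and of weight $n(n-1)$ in a disc when $n\ge2$. By Proposition \ref{prop-iso} and Lemma \ref{lem-orb}, the numbers $\orb_k\Sigma_p(\n)$ do not change when $K=1$ is deformed to any positive radial coefficient. We write $Z(X^k)$ for the series in which each $X_q$ is replaced by $X_q^k$.

\begin{proposition}\label{prop-ann}
In a round annulus, for $\n\ne0$, $k\ge1$ and large $p$,
\[
\orb_k\Sigma_p(\n)=\frac1k\big[\log Z(X^k)\big]_\n .
\]
\end{proposition}

\begin{proof}
The map $z\mapsto z^k$ identifies the $\Z_k$-invariant solutions with the solutions in another annulus, with a radial coefficient. Each cluster there lifts to $k$ clusters of the same charge, and the orders of the isotropy groups are multiplied by $k$. So it suffices to treat $k=1$. Let $n=|\n|$, and let $w_0=-(r-r_0)^2$, where the circle $r=r_0$ lies in the annulus. We may take $K=e^{Tw_0}$. Let $J$ be the corresponding functional and $\Sigma$ its set of critical points of type $\n$.

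\smallskip
\emph{Step 1. A torque parameter.}
We would like to add $\lambda\theta$ to $w_0$, but $\theta$ is not single valued. We therefore cut it at angles where $u$ has no cluster. Let $\psi$ be smooth and $2\pi$-periodic, with $\psi'=1$ outside $(-\frac1n,\frac1n)+2\pi\Z$. Put
\[
\beta_u(\alpha)=\Big(1-p^2\int_{|\theta-\alpha|<2/n}|u|^{p+1}dx\Big)_+,\qquad
\vartheta_u(\theta)=\frac{\int_0^{2\pi}\psi(\theta-\alpha)\beta_u(\alpha)\,d\alpha}{\int_0^{2\pi}\beta_u(\alpha)\,d\alpha}.
\]
The function $\vartheta_u$ depends continuously on $u$ in the open set where $\beta_u\not\equiv0$. It belongs to the closed convex hull of the translates of $\psi$, which is compact in $C^2$. For $0\le s\le1$ and $|\lambda|\le2$ define
\[
w=w_0+s\cos\theta+\lambda\vartheta_u,\qquad \mathcal F_s(u,\lambda)=u-(-\Delta)^{-1}\big(e^{Tw}|u|^{p-1}u\big).
\]
All these $w$ lie in a fixed compact, rotation invariant family $\mathcal W$ with $\partial_\nu w<0$.

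Consider the compact set of all solutions of type $\n$ with $K=e^{Tw}$, $w\in\mathcal W$. Since $n$ arcs of length $4/n$ cannot cover the circle, Proposition \ref{prop-tree} shows that $\beta_u\not\equiv0$ on this set. It also shows that $\beta_u$ vanishes within angular distance $3/(2n)$ of each $\xi_j$. Hence, for large $p$,
\begin{equation}\label{slope}
\vartheta_u'=1\quad\text{within angular distance $1/(2n)$ of each }\xi_j .
\end{equation}
Let $\Theta$ be the first phase in \eqref{phases}, extended to a neighborhood of this set, and let $\theta_*=\pi/2$. By Lemma \ref{lem-loc} and \eqref{slope}, a zero of $\mathcal F_s$ of type $\n$ satisfies
\begin{equation}\label{pos}
\big||\xi_j|-r_0\big|+|\lambda-s\sin(\arg\xi_j)|\le C T^{-1/2}\qquad\text{for all }j,
\end{equation}
with $C$ independent of $T$. In particular $|\lambda|<2$. So the zeros of type $\n$ of the homotopy $(\mathcal F_s,\Theta-\theta_*)$ form an isolated set. Let $\mathfrak D$ be the common degree of its slices.

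\smallskip
\emph{Step 2. At $s=0$ we have $\mathfrak D=2n\orb\Sigma$.}
For $u\in H^2\cap H_0^1$ put $\dot u=-\partial_\theta u\in H_0^1$. Integration by parts gives
\[
\langle\mathcal F_0(u,\lambda),\dot u\rangle=-\lambda T\int\vartheta_u'\,e^{Tw}F_p(u),\qquad
\langle\nabla J(u)-\lambda Au,\dot u\rangle=-\lambda\|Au\|^2 .
\]
By \eqref{slope} and Proposition \ref{prop-tree}, the integral is positive at all zeros of $\mathcal F_0$ of type $\n$. So these zeros are exactly $\Sigma\times\{0\}$. Near this set, a zero of a convex combination of $\mathcal F_0$ and $\nabla J-\lambda A$ lies in $H^2$. By the two identities it has $\lambda=0$, and hence $u\in\Sigma$. The claim follows from Lemma \ref{lem-orb}.

\smallskip
\emph{Step 3. Computation at $s=1$.}
Put $\alpha(\lambda)=\arcsin\lambda$, extended by $\pm\pi/2$ for $\pm\lambda\ge1$. By \eqref{pos}, for large $T$ each cluster is close to one of the two points with polar coordinates
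\[
a'(\lambda)=(r_0,\alpha(\lambda)),\qquad a''(\lambda)=(r_0,\pi-\alpha(\lambda)).
\]
Assign each cluster to the nearer point. This gives a splitting $\n=\n'+\n''$. With $\ell=|\n'|-|\n''|$, the phase $\Theta(u)$ is close to $2\ell\alpha(\lambda)$ modulo $2\pi$. Since $\theta_*\notin\pi\Z$, the equation $\Theta=\theta_*$ forces $\ell\ne0$. It also forces $\lambda$ to be close to one of the exactly $|\ell|$ roots $\lambda_*\in(-1,1)$ of
\[
2\ell\alpha(\lambda_*)=\theta_*\pmod{2\pi}.
\]
The zeros thus split into isolated sets indexed by $(\n',\n'',\lambda_*)$.

Fix one of them, and a small interval around $\lambda_*$ that does not depend on $T$. When $\lambda$ is an endpoint of this interval, $\Theta-\theta_*$ has the sign of $\ell(\lambda-\lambda_*)$ at all zeros of $\mathcal F_1$ with the splitting $(\n',\n'')$. So we may deform the second equation linearly to $\ell(\lambda-\lambda_*)=0$. The degree of our set is therefore $\sgn\ell$ times the degree of the zeros of $\mathcal F_1(\cdot,\lambda_*)$ with this splitting.

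Let $\omega'\Subset\omega$ consist of small discs around $a'(\lambda_*)$ and $a''(\lambda_*)$, and impose the condition in (II). Deform $\vartheta_u$ linearly to a fixed periodic function whose derivative is $1$ on $\overline\omega$. The derivative at the concentration points stays equal to $1$, so \eqref{pos} persists and the set remains isolated. For the resulting function $w$, the point $a'(\lambda_*)$ is a non-degenerate maximum and $a''(\lambda_*)$ is a non-degenerate saddle. The homotopy of Lemma \ref{lem-split} preserves the type in each disc. By \eqref{factors}, the degree in question is $[Z]_{\n'}[Z^{-1}]_{\n''}$.

Let $\mathcal D=\sum_qX_q\,\partial/\partial X_q$. Summing over the $|\ell|$ roots and over all splittings, we get
\begin{align*}
\mathfrak D&=\sum_{\n'+\n''=\n}\big(|\n'|-|\n''|\big)[Z]_{\n'}[Z^{-1}]_{\n''}\\
&=\big[Z^{-1}\mathcal DZ-Z\,\mathcal D(Z^{-1})\big]_\n=2[\mathcal D\log Z]_\n=2n[\log Z]_\n .
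\end{align*}
Comparison with Step 2 proves the proposition.
\end{proof}

\begin{proposition}\label{prop-disc}
In the unit disc, for large $p$, the set $\Sigma_p(\n)$ is empty if $(\sum n_qq)^2>\sum n_qq^2$. If $(\sum n_qq)^2<\sum n_qq^2$, then for $k\ge1$ and large $p$,
\[
\orb_k\Sigma_p(\n)=\frac1k\big[Z(X)\log Z(X^k)\big]_\n .
\]
\end{proposition}

\begin{proof}
For a sequence of solutions of type $\n$ of the Dirichlet problem in $B(0,R)$, identity \eqref{poh} with $Y=x$ gives
\begin{equation}\label{virial}
\pi\sum n_qq^2+\sum_{a\in S}E_a\,a\cdot\nabla\log K(a)=\frac R2\int_{\partial B(0,R)}(\partial_\nu u_*)^2 .
\end{equation}
Since $\int\partial_\nu u_*=-2\pi\sum n_qq$, the right side is at least $\pi(\sum n_qq)^2$, and it tends to this value as $S$ shrinks to the origin. Taking $K=1$ proves the first assertion.

Now assume the opposite strict inequality. It implies $|\n|\ge2$, so the second phase in \eqref{phases} is available. Let $w$ be smooth and radial, with $w=r^2$ for $r\le\frac14$, $w'>0$ on $(0,\frac12)$ and $w'<0$ on $(\frac12,1]$. Let
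\[
\omega=\omega_0\cup\omega_1,\qquad\omega_0=B(0,\tfrac14),\qquad\omega_1=\{\tfrac13<r<\tfrac23\},
\]
and let $\omega'\Subset\omega$ be a rotation invariant neighborhood of the critical set of $w$. Deform $K$ to $e^{Tw}$, and then $\tau$ from $0$ to $1$, as in Section \ref{sec-deg}. The second deformation is variational. Indeed, its solutions correspond to the critical points of the invariant functional
\[
\frac12\|u_1\|^2+\frac12\|u_2\|^2-\int_\Omega KF_p\big(\sqrt{1-\tau}\,u_1+\sqrt\tau\,u_2\big)
\]
on $H_0^1(\Omega)\times H_0^1(\omega)$. At $\tau=0$ and at $\tau=1$ one of the two variables enters only through a positive definite quadratic form, which does not affect $\orb_k$. So we may compute $\orb_k$ for the problem \eqref{local} on $\omega_0\cup\omega_1$.

Let $\n'$ be the type in $\omega_0$ and $\n''$ the type in $\omega_1$. In $\omega_0$, Lemma \ref{lem-loc} gives $|a|\le CT^{-1/2}$, and $a\cdot\nabla\log K(a)\ge0$. Thus \eqref{virial} excludes $\n'=\n$ for large $T$. For $\n''\ne0$ we use \eqref{prod}. In $\omega_1$ we have $\partial_\nu w<0$, so the last condition in \eqref{local} holds automatically by Lemma \ref{lem-loc}. By Proposition \ref{prop-ann}, this factor is $\frac1k[\log Z(X^k)]_{\n''}$. In $\omega_0$, the degree among $\Z_k$-invariant functions equals the degree among all functions, since by (S) both equal the radial degree. By Lemma \ref{lem-split} we may localize at the minimum of $w$, and this degree is $[Z_0]_{\n'}=[Z]_{\n'}$. Summing over $\n'+\n''=\n$ gives the formula.
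\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-orb}]
Take $k=1$ in Propositions \ref{prop-ann} and \ref{prop-disc}.
\end{proof}

\section{Exponentially many nodal solutions}\label{sec-exp}

By an \emph{$n$-peak solution} we mean a solution with $n_+$ clusters of limit charge $\gamma_1$, $n_-$ clusters of limit charge $-\gamma_1$, and no other clusters, where $n_++n_-=n$. By Lemma \ref{lem-gap}, all its limit trees are simple. So $E_p(u)=8\pi en+o(1)$, $\|u\|_\infty=\sqrt e+o(1)$, and $u$ has constant sign on each cluster. By the Poincar\'e inequality, every nodal domain meets $\{|u|\ge\frac12\}$ when $p$ is large. Hence $u$ is nodal exactly when $n_+,n_-\ge1$.

\begin{lemma}\label{lem-index}
For large $p$, the Morse index plus the nullity of any $n$-peak solution of \eqref{P} is at most $4n$.
\end{lemma}

\begin{proof}
We argue along a sequence $p\to\infty$. Let $y$ be a maximum point of $|u|$ in a cluster, say with $u(y)>0$. Then $u>0$ in $B=B(y,e^{-\delta p})$. Put
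\[
\e_p^{-2}=pu(y)^{p-1},\qquad v_p(z)=p\Big(\frac{u(y+\e_pz)}{u(y)}-1\Big),\qquad V_p=\Big(1+\frac{v_p}p\Big)^{p-1}.
\]
We have $v_p\le v_p(0)=0$ and $-\Delta v_p=(1+v_p/p)^p$. By elliptic estimates and the classification in \cite{ChL}, $v_p\to W=-2\log(1+|z|^2/8)$ in $C^2_{loc}(\R^2)$, and $\int e^W=8\pi$.

We use the notation of the proof of Proposition \ref{prop-tree}. Since $\int_B\rho\to8\pi\sqrt e$, the mass of $\rho$ in $B\setminus B(y,R\e_p)$ is small for large $R$. By \eqref{good}, each disc $B(x_i,r(x_i)/2)$ in this cluster meets $B(y,R\e_p)$, and then its radius is $O(\e_p)$. Hence $|x_i-y|=O(\e_p)$. By \eqref{point}, $v_p$ has bounded oscillation on circles around the origin. Its mean $\bar v_p$ satisfies $r\bar v_p'(r)\le-\frac72$ for large $r$, because $u>0$ in $B$. Consequently
\begin{equation}\label{decay}
V_p(z)\le C(1+|z|)^{-3}\qquad\text{for }y+\e_pz\in B.
\end{equation}

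Suppose that $\int_\Omega|\nabla\phi|^2-p|u|^{p-1}\phi^2\le0$ on a space of dimension $4n+1$. Outside the $n$ discs the potential is at most $p2^{1-p}$. So the sum over the discs of the forms $\int_B\frac12|\nabla\phi|^2-p|u|^{p-1}\phi^2$ is negative definite on that space. One of these forms is then negative definite on a five-dimensional subspace of $H^1(B)$. Rescale this subspace and choose a basis that is orthonormal for the weight $V_p$. The basis functions have bounded Dirichlet integrals, so their mean squares on the circle of radius $r\ge2$ are $O(\log r)$. By \eqref{decay}, their weak limits are orthonormal for the weight $e^W$. On their span, $\int|\nabla\phi|^2\le2\int e^W\phi^2$. This is impossible, because by stereographic projection the eigenvalues of $-\Delta\phi=\lambda e^W\phi$ are $0,1,1,1,3,\dots$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exp}]
We count the nodal $n$-peak solutions, and may assume that there are finitely many. The stated properties of these solutions were proved above.

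The degree of an isolated solution is the alternating sum of the dimensions of its critical groups \cite{Ch}. So for $g\ge2$, Theorem \ref{thm-deg} and \eqref{coef} give the lower bound
\[
\sum_{n_+=1}^{n-1}\binom{n+g-2}n\binom n{n_+}=(2^n-2)\binom{n+g-2}n .
\]
Let now $g\le1$. There is a conformal map $\Phi:D\to\Omega$, where $D$ is the unit disc or a round annulus. It is smooth up to the boundary, and $\Phi'\ne0$ on $\overline D$.

\smallskip
\emph{Step 1. An energy interval that contains only $n$-peak solutions.}
Take $h$, $M$ and $\e_0$ from Lemma \ref{lem-h}. For $0\le s\le1$ put
\[
K_s=1-s+s|\Phi'|^2,\qquad I_s(u)=\frac12\|u\|^2-\int_DK_sF_p(u),\qquad c_\pm=\frac{8\pi en\pm\e_0}{2p}.
\]
By \eqref{F}, a critical point satisfies $2pI_s(u)=(1+O(1/p))E_p(u)$. Proposition \ref{prop-tree} and Lemma \ref{lem-h} show that the critical points with $c_-\le I_s(u)\le c_+$ satisfy
\[
2pI_s(u)=8\pi en+o(1),\qquad\|u\|_\infty=\sqrt e+o(1)<M,
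\]
uniformly in $s$. So for large $p$ the levels $c_\pm$ are regular, and these critical points are exactly the $n$-peak solutions for the pure power with coefficient $K_s$. For $s=1$ they correspond, via $\Phi$, to the $n$-peak solutions of \eqref{P} in $\Omega$.

The modification of the nonlinearity changes neither critical groups nor the numbers $\orb_k$. Indeed, by elliptic regularity, all convex combinations of the two functionals have the same critical points near these solutions.

\smallskip
\emph{Step 2. A cohomology group that does not depend on $s$.}
Fix $p$. Let $\mathcal P$ be the closed $\sigma$-neighborhood in $H_0^1(D)$ of the union of the cones $\mathcal P^\pm=\{\pm u\ge0\}$. The maximum principle and the Sobolev inequality give
\[
\dist\big(u-\nabla I_s(u),\mathcal P^\pm\big)\le C_p\dist(u,\mathcal P^\pm)^p .
\]
As in \cite{BLW}, it follows that for small $\sigma$ the set $\mathcal P$ is invariant under the descending gradient flows and contains no nodal critical point. Put
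\[
\mathcal X_s=\big(\{I_s\le c_+\}\cup\mathcal P,\ \{I_s\le c_-\}\cup\mathcal P\big).
\]
By \eqref{F}, the Palais--Smale condition holds uniformly in $s$. Near the levels $c_\pm$, therefore, $\|\nabla I_s\|$ is bounded below. There we also have
\[
|\partial_sI_s(u)|\le C\int_DF_p(u)\le C\big(1+\|u\|\,\|\nabla I_s(u)\|\big).
\]
Hence the field $-|\partial_sI_s|\,\nabla I_s/\|\nabla I_s\|^2$, cut off away from these levels, has at most linear growth. Following it while the parameter moves at unit speed from $s$ to $s'$ gives a map of pairs $\eta_{s,s'}:\mathcal X_s\to\mathcal X_{s'}$. The compositions $\eta_{s,0}\circ\eta_{0,s}$ and $\eta_{s,1}\circ\eta_{1,s}$, $0\le s\le1$, show that $\eta_{0,1}$ is a homotopy equivalence. By the Morse inequalities for $\mathcal X_1$, the number that we want to estimate is at least
\[
\dim H^*(\mathcal X_1)=\dim H^*(\mathcal X_0).
\]

\smallskip
\emph{Step 3. Equivariant cohomology.}
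The pair $\mathcal X_0$ is rotation invariant. Let $\Sigma$ be the set of nodal $n$-peak solutions in $D$. Perturb $I_0$ near $\Sigma$ as in Section \ref{sec-pre}; this does not change $\mathcal X_0$. Let $N_i$ be the negative space of the Hessian at a point of the $i$-th orbit. It is a representation of $\Z_{k_i}$, and $\mu_i=\dim N_i\le4n$ by Lemma \ref{lem-index}.

In equivariant Morse theory \cite{Wa,Ch}, this orbit contributes $H^*_{\Z_{k_i}}(N_i,N_i\setminus\{0\})$. This group is $\Q$ in degree $\mu_i$ if $\Z_{k_i}$ preserves the orientation of $N_i$, and zero otherwise. So $H^*_{S^1}(\mathcal X_0)$ is finite-dimensional and vanishes above degree $4n$. Its Euler characteristic is
\[
\chi_n=\sum_i\frac1{k_i}\sum_{\varrho\in\Z_{k_i}}(-1)^{\mu_i}\det(\varrho|_{N_i})
=\sum_i\frac1{k_i}\sum_{\varrho\in\Z_{k_i}}(-1)^{\dim N_i^\varrho},
\]
where $N_i^\varrho$ is the subspace fixed by $\varrho$. If $\varrho$ has order $k$, then $\dim N_i^\varrho$ is the Morse index of the orbit among $\Z_k$-invariant functions. Grouping the rotations by their order gives
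\begin{equation}\label{euler}
\chi_n=\sum_{k\ge1}\varphi(k)\orb_k\Sigma,
\end{equation}
where $\varphi$ is Euler's function. Only divisors of the weight of the phase contribute.

The Gysin sequence gives $\dim H^j_{S^1}\le\dim H^{j-2}_{S^1}+\dim H^j$. Iterating, and summing over $j\le4n$, we obtain
\begin{equation}\label{gysin}
\dim H^*(\mathcal X_0)\ge\frac{|\chi_n|}{2n+1}.
\end{equation}

\smallskip
\emph{Step 4. Evaluation of $\chi_n$.}
Only the variables $x=X_{\gamma_1}$ and $y=X_{-\gamma_1}$ matter, so we may replace $Z$ by $1-x-y$. For the annulus, Proposition \ref{prop-ann} and \eqref{euler} give
\[
-\chi_n=\frac1n\sum_{k\mid n}\varphi(k)\big(2^{n/k}-2\big)\ge\frac{2^n-2}n .
\]
Together with \eqref{gysin}, this proves the theorem for $g=1$.

For the disc, $n$ is not a square, so Proposition \ref{prop-disc} applies to all pairs $(n_+,n_-)$. The part of degree $n$ of $(1-x-y)\log(1-x-y)$ is $(x+y)^n/(n(n-1))$. For $2\le k\le n$, the absolute values of the coefficients of degree $n$ of $(1-x-y)\log(1-x^k-y^k)$ add up to at most $2^{1+n/2}$. For $k>n$ they vanish. Hence
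\[
\chi_n=\frac1{n(n-1)}\sum_{|2j-n|<\sqrt n}\binom nj+O\big(n2^{n/2}\big).
\]
By the de Moivre--Laplace theorem, $2^{-n}$ times the sum tends to
\[
\frac1{\sqrt{2\pi}}\int_{-1}^1e^{-t^2/2}\,dt>0.68 .
\]
So $\chi_n\ge0.6\cdot2^n/n^2$ for $n\ge n_0$, where $n_0\ge3$ is absolute. By \eqref{gysin}, the number of solutions is at least $2^n/(4n^3)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLW} {\sc T. Bartsch, Z. Liu and T. Weth}, {\em Sign changing solutions of superlinear Schr\"odinger equations}, Comm. Partial Differential Equations, 29 (2004), pp.~25--42.

\bibitem{BP} {\sc T. Bartsch and A. Pistoia}, {\em Critical points of the $N$-vortex Hamiltonian in bounded planar domains and steady state solutions of the incompressible Euler equations}, SIAM J. Appl. Math., 75 (2015), pp.~726--744.

\bibitem{BPW} {\sc T. Bartsch, A. Pistoia and T. Weth}, {\em $N$-vortex equilibria for ideal fluids in bounded planar domains and new nodal solutions of the sinh-Poisson and the Lane--Emden--Fowler equations}, Comm. Math. Phys., 297 (2010), pp.~653--686; erratum, 333 (2015), p.~1107.

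\bibitem{BIP} {\sc L. Battaglia, I. Ianni and A. Pistoia}, {\em New solutions for the Lane--Emden problem on planar domains}, J. Funct. Anal. (2025); arXiv:2407.15742.

\bibitem{Ch} {\sc K.-C. Chang}, {\em Infinite Dimensional Morse Theory and Multiple Solution Problems}, Birkh\"auser, Boston, 1993.

\bibitem{CL} {\sc C.-C. Chen and C.-S. Lin}, {\em Topological degree for a mean field equation on Riemann surfaces}, Comm. Pure Appl. Math., 56 (2003), pp.~1667--1727.

\bibitem{ChL} {\sc W. Chen and C. Li}, {\em Classification of solutions of some nonlinear elliptic equations}, Duke Math. J., 63 (1991), pp.~615--622.

\bibitem{CCZ} {\sc Z. Chen, Z. Cheng and H. Zhao}, {\em Sharp estimates and non-degeneracy of low energy nodal solutions for the Lane--Emden equation in dimension two}, arXiv preprint, June 2023.

\bibitem{Da} {\sc E. N. Dancer}, {\em A new degree for $S^1$-invariant gradient mappings and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 2 (1985), pp.~329--370.

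\bibitem{DGIP} {\sc F. De Marchis, M. Grossi, I. Ianni and F. Pacella}, {\em $L^\infty$-norm and energy quantization for the planar Lane--Emden problem with large exponent}, Arch. Math. (Basel), 111 (2018), pp.~421--429.

\bibitem{DIP} {\sc F. De Marchis, I. Ianni and F. Pacella}, {\em Asymptotic analysis and sign-changing bubble towers for Lane--Emden problems}, J. Eur. Math. Soc., 17 (2015), pp.~2037--2068.

\bibitem{EMP1} {\sc P. Esposito, M. Musso and A. Pistoia}, {\em Concentrating solutions for a planar elliptic problem involving nonlinearities with large exponent}, J. Differential Equations, 227 (2006), pp.~29--68.

\bibitem{EMP2} {\sc P. Esposito, M. Musso and A. Pistoia}, {\em On the existence and profile of nodal solutions for a two-dimensional elliptic problem with large exponent in nonlinearity}, Proc. Lond. Math. Soc. (3), 94 (2007), pp.~497--519.

\bibitem{GGP1} {\sc M. Grossi, C. Grumiau and F. Pacella}, {\em Lane--Emden problems: asymptotic behavior of low energy nodal solutions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 30 (2013), pp.~121--140.

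\bibitem{GGP2} {\sc M. Grossi, C. Grumiau and F. Pacella}, {\em Lane Emden problems with large exponents and singular Liouville equations}, J. Math. Pures Appl., 101 (2014), pp.~735--754.

\bibitem{ILY} {\sc I. Ianni, P. Luo and S. Yan}, {\em Morse index, topological degree and local uniqueness of multi-spikes solutions to the Lane--Emden problem in dimension two}, arXiv:2506.12905.

\bibitem{IS} {\sc I. Ianni and A. Salda\~na}, {\em Sharp asymptotic behavior of radial solutions of some planar semilinear elliptic problems}, J. Differential Equations, 304 (2021), pp.~102--164.

\bibitem{IV} {\sc J. Ize and A. Vignoli}, {\em Equivariant Degree Theory}, de Gruyter, Berlin, 2003.

\bibitem{Ku} {\sc C. Kuhl}, {\em Equilibria for the $N$-vortex-problem in a general bounded domain}, arXiv:1502.06225.

\bibitem{LLWYZ} {\sc Y. Lee, H. Li, J. Wei, W. Yang and L. Zhang}, {\em The topological degree of the regular $SU(3)$ Toda system}, arXiv:2611.20013.

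\bibitem{Lo} {\sc S. \L ojasiewicz}, {\em Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.

\bibitem{ON} {\sc K. A. O'Neil}, {\em Stationary configurations of point vortices}, Trans. Amer. Math. Soc., 302 (1987), pp.~383--425.

\bibitem{Pa} {\sc F. Pacella}, {\em Central configurations of the $N$-body problem via equivariant Morse theory}, Arch. Rational Mech. Anal., 97 (1987), pp.~59--74.

\bibitem{PR} {\sc A. Pistoia and T. Ricciardi}, {\em New sign-changing solutions for the 2D Lane--Emden problem with large exponents}, arXiv:2312.07164.

\bibitem{RW} {\sc X. Ren and J. Wei}, {\em On a two-dimensional elliptic problem with large exponent in nonlinearity}, Trans. Amer. Math. Soc., 343 (1994), pp.~749--763.

\bibitem{ST} {\sc J.-C. Saut and R. Temam}, {\em Generic properties of nonlinear boundary value problems}, Comm. Partial Differential Equations, 4 (1979), pp.~293--319.

\bibitem{Th} {\sc P.-D. Thizy}, {\em Sharp quantization for Lane--Emden problems in dimension two}, Pacific J. Math., 300 (2019), pp.~491--497.

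\bibitem{WWWZ} {\sc K. Wang, J. Wei, K. Wu and H. Zhao}, {\em On bubble tree convergence in the two-dimensional Lane--Emden problem}, arXiv:2612.16443.

\bibitem{Wa} {\sc A. G. Wasserman}, {\em Equivariant differential topology}, Topology, 8 (1969), pp.~127--150.

\bibitem{Wi} {\sc E. Witten}, {\em Supersymmetry and Morse theory}, J. Differential Geom., 17 (1982), pp.~661--692.

\end{thebibliography}

\end{document}
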